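\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\CP{\C P^2}
\def\bCP{\overline{\C P}{}^2}
\def\p{\partial}
\def\sm{\setminus}
\def\wh{\widehat}
\DeclareMathOperator{\germ}{germ}
\DeclareMathOperator{\Int}{int}

\title[2--complexes in exotic 4--manifolds]{Heegaard Floer homology and 2--complexes in exotic 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Using Heegaard Floer invariants of the singular points of piecewise linear surfaces, we show that the existence of a PL embedding of a finite 2--complex in a 4--manifold depends on the smooth structure. Embeddability of $k$--complexes in a closed oriented $(k-1)$--connected $2k$--manifold is known to be determined by the intersection form for $k\ne2$; we settle the remaining case in the negative. The method distinguishes infinitely many smooth structures on the K3 surface, and also distinguishes an exotic $\R^4$ from the standard one.
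\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a finite 2--dimensional simplicial complex and let $X$ be a smooth 4--manifold. We say that $K$ \emph{embeds} in $X$ if there is an injective piecewise linear (PL) map $K\to X$. Nothing else is prescribed: the map may lie in any homotopy class and may be locally knotted in any way. A basic problem is to determine which properties of $X$ govern the existence of such a map. Smooth structures are often distinguished by the genera of smooth surfaces in given homology classes. That method does not apply directly here, because a surface in $K$ may be sent to any class, and its image may acquire cone points on arbitrarily complicated knots.

We show that both difficulties are overcome by a suitable choice of $K$. The simplest consequence is the following.

\begin{theorem}\label{thm:first}
There is a finite 2--complex that embeds in $3\CP\#20\bCP$ but does not embed in the homeomorphic manifold $K3\#\bCP$.
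\end{theorem}

The proof has three parts. We build $K$ inside one manifold $X$ and study an arbitrary embedding of $K$ in a second manifold $Y$.

\begin{enumerate}
\item A subcomplex of $K$ is forced to carry all of $H_2(Y;\Q)$. Any sphere disjoint from it lies in a region without rational second homology. The correction terms of the sum of the knots at its singular points then vanish.

\item The knot at a singular point depends only on the germ of the surface there. The germs of two parallel surfaces form an integral linear combination of the germs of small spheres. Hence the singularities on the images of the two surfaces cancel, as far as knot Floer homology can see.

\item The adjunction inequality in $Y$ therefore applies to these singular surfaces as though they were smooth. This bounds the basic classes of $Y$ in terms of genera in $X$.
\end{enumerate}

\subsection{The question of topological invariance}
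For $k\ge3$, whether a $k$--complex embeds in a closed $(k-1)$--connected PL $2k$--manifold depends only on the intersection form of the manifold. This follows from the criterion of Pat\'ak and Tancer \cite[Theorems 4 and 6]{PT}; see Skopenkov \cite{Sk} for an explicit formulation and for the earlier contributions of Harris, Johnson and Krushkal. For $k=1$ the corresponding statement follows from the classification of surfaces. By Freedman's theorem \cite{FQ}, the case left open is the following.

\begin{question}\label{q:one}
Do homeomorphic closed simply connected smooth 4--manifolds admit embeddings of the same finite 2--complexes?
\end{question}

Theorem~\ref{thm:first} answers this negatively. It is deduced in Section~\ref{S:proof} from our main result, Theorem~\ref{thm:main}, which applies to every closed simply connected $X$. That result also separates infinite families.

\begin{theorem}\label{thm:K3}
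There are complex surfaces $X_1,X_2,\ldots$, all homeomorphic to the K3 surface, and finite 2--complexes $K_1,K_2,\ldots$, such that $K_i$ embeds in $X_i$ but in no $X_j$ with $j>i$.
\end{theorem}

When there is no second homology, a further argument is needed. It is given in Section~\ref{S:R4}, where we prove the following.

\begin{theorem}\label{thm:R4}
There is a finite 2--complex that embeds in a smooth manifold homeomorphic to $\R^4$, but does not embed in $\R^4$, or in any smooth rational homology 4--sphere.
\end{theorem}

\section{Background: PL surfaces and embeddings of 2--complexes}

Section~\ref{sec:sing} fixes our conventions and recalls the local structure of PL surfaces. Section~\ref{sec:known} describes earlier work on embedding problems in dimension four. We refer to \cite{RS} for regular neighborhoods and general position.

\subsection{Singular points of PL surfaces}\label{sec:sing}
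Maps and manifolds are PL unless stated otherwise, and we identify PL and smooth structures in dimension four. All 4--manifolds are connected and oriented. Surfaces are compact and oriented, but may be disconnected. A \emph{2--complex} in a 4--manifold is a compact 2--dimensional subpolyhedron of its interior. A finite union of these is again one, and lies in the 2--skeleton of a triangulation.

An \emph{immersed surface} in a 4--manifold $Y$ is a locally injective map $G\to Y$. We do not assume general position, so different sheets may coincide. A small neighborhood of an interior point $x\in G$ is mapped to the cone on a knot $k_x\subset S^3$, the \emph{local knot} at $x$. This knot is trivial except at finitely many \emph{singular points}. If there are none, $G$ is \emph{locally flat}. It then has a normal disk bundle, whose Euler number is denoted $e(G)$ when $G$ is closed. A locally flat embedded surface can be smoothed.

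Let $F\subset Y$ be a closed connected embedded surface, and let $k(F)$ be the connected sum of its local knots. A regular neighborhood $B$ of an arc in $F$ through all the singular points is a 4--ball, the knot $F\cap\p B$ is $k(F)$, and $F\sm\Int B$ is locally flat; see \cite{FM} and \cite[Section 3.1]{BL}. In the same way, a regular neighborhood $N(D)$ of a properly embedded disk $D$ is a 4--ball, and $\p D\subset\p N(D)$ is the sum of the local knots of $D$.

If two sheets meet at an isolated point, their \emph{local intersection number} is the linking number of their links at that point. For two closed surfaces meeting in finitely many points, the homological intersection number is the sum of the local ones.

\subsection{Known obstructions}\label{sec:known}
The classical obstruction to embedding a $k$--complex in $\R^{2k}$ is due to van Kampen \cite{vK}. Its extension to $2k$--manifolds is expressed through the intersection form \cite{PT,Sk}. Freedman, Krushkal and Teichner \cite{FKT} showed that it is incomplete for 2--complexes in $\R^4$, and further obstructions appear in \cite{Kr,AN}. To our knowledge, none of these has been shown to depend on the smooth structure. In the other direction, Kranjc \cite{Kj} used Freedman's work to construct tame topological embeddings of 2--complexes in $\R^4$. In codimension at least three, Bryant's approximation theorem \cite{Br} shows that embeddability depends only on the homeomorphism type of the target.

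Correction terms were used by Borodzik and Livingston \cite{BL} to constrain the singular points of a sphere whose exterior is a rational homology ball, and by Levine and Lidman \cite{LL} to obstruct PL spines. The results closest to ours concern embeddings that satisfy a side condition. Hayden and Piccirillo \cite{HP} showed that the existence of a PL spine in a 4--manifold with boundary depends on the smooth structure; there the embedding must be a homotopy equivalence. Manolescu, Marengon and Piccirillo \cite{MMP} distinguished the two manifolds of Theorem~\ref{thm:first} by the knots that bound null-homologous disks in them; there the singularity and the homology class are both prescribed.

\section{Germs, intersection numbers, and second homology}

This section contains the constructions of 2--complexes needed for Theorem~\ref{thm:first}. We let $M$ be any 4--manifold.

\subsection{Relations among germs}

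\begin{definition}
Let $j\colon G\to M$ be a closed immersed surface. Each $x\in G$ determines a germ of a subset of $M$ at $j(x)$, namely that of the image of a small neighborhood of $x$. We let $\germ(G)$ be the function assigning to $y\in M$ the formal sum of the germs determined by the points of $j^{-1}(y)$. Orientations are ignored, and such functions are added pointwise.

A 2--sphere in $M$ is \emph{small} if it is embedded and lies in the interior of a 4--ball.
\end{definition}

\begin{lemma}\label{lem:product}
Let $G$ be a closed surface, and let $j\colon G\times[0,1]\to\Int M$ be locally injective and injective on each segment $\{x\}\times[0,1]$. Let $G_0,G_1$ be its restrictions to the two ends. Then there are finitely many small spheres $S_a$ and integers $n_a$ such that
\[\germ(G_0)+\germ(G_1)=\sum_a n_a\germ(S_a).\]
\end{lemma}

\begin{proof}
For a compact subsurface $U\subset G$, let $\beta(U)$ be the germ function of the restriction of $j$ to $\p(U\times[0,1])$. The left hand side of the formula is $\beta(G)$.

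Suppose that $U_1$, $U_2$, their union and their intersection are subsurfaces, and that $U_1\sm U_2$ and $U_2\sm U_1$ have disjoint closures. Near any point of $G$ one of $U_1,U_2$ contains the other, so there the pair $\{U_1,U_2\}$ coincides with the pair $\{U_1\cup U_2,U_1\cap U_2\}$. Consequently
\begin{equation}\label{eq:incl}
\beta(U_1\cup U_2)=\beta(U_1)+\beta(U_2)-\beta(U_1\cap U_2).
\end{equation}

By compactness, $j$ is injective on $U\times[0,1]$ for every sufficiently small disk $U$. The image is then a 3--ball, whose regular neighborhood is a 4--ball. Thus $\beta(U)$ is the germ function of a small sphere.

Take a handle decomposition of $G$ with sufficiently small handles. When a handle is attached to a subsurface $U_1$, apply \eqref{eq:incl} with $U_2$ the disk consisting of the handle and a thin regular neighborhood in $U_1$ of its attaching region. The intersection $U_1\cap U_2$ is empty, a pair of disks, or an annulus. In the last case apply \eqref{eq:incl} once more, writing the annulus as a union of two disks that overlap in two disks. By induction, $\beta(G)$ is an integral combination of terms $\beta(U)$ with $U$ a small disk.
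\end{proof}

\subsection{Local intersection numbers}
The next lemma is a local form of van Kampen's argument. We use the theorem of Conway and Gordon \cite{CG} and Sachs \cite{Sa}: for any embedding in $S^3$ of the complete graph on six vertices, the linking numbers of the ten pairs of disjoint triangles have odd sum.

\begin{lemma}\label{lem:odd}
Let two disks in $M$ meet transversely at an interior point $v$. Every neighborhood of $v$ contains a 2--complex $P_v$, which is a union of embedded spheres $S_1,S_1',\ldots,S_{10},S_{10}'$, with the following property. For every embedding $f$ of the union of $P_v$ and the two disks in a 4--manifold, the local intersection number $i_v$ of the images of the disks at $f(v)$ satisfies
\[i_v\equiv1+\sum_{a=1}^{10}f(S_a)\cdot f(S_a')\pmod 2.\]
\end{lemma}

\begin{proof}
Choose a chart centered at $v$ in which the disks are $\R^2\times0$ and $0\times\R^2$. Take a small triangle around the origin in each plane. The convex hull $\Pi$ of these triangles $T_1,T_2$ has boundary $\p T_1*\p T_2$. This boundary contains the complete graph on the six vertices, and also the eighteen triangles spanned by them other than $T_1$ and $T_2$.

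The complement of an open facet in $\p\Pi$ is a 3--ball containing the graph. An outer collar on this 3--ball is a 4--ball. Inside that 4--ball, form the cone on the graph from an interior point $o$. For each of the twenty triangles $\sigma$, the union of $\sigma$ with the cone on $\p\sigma$ is a sphere. We pair the spheres of complementary triangles, and let $P_v$ be the union of all twenty.

The two spheres of a pair meet only at $o$, except that the spheres of $T_1$ and $T_2$ also meet at $v$. The link of $f(o)$ in $f(P_v)$ is a complete graph on six vertices in $S^3$, so the ten local intersection numbers at $f(o)$ have odd sum. The only other contribution to $\sum f(S_a)\cdot f(S_a')$ is $\pm i_v$.
\end{proof}

\subsection{Complexes that carry the second homology}
Let $X$ be closed and simply connected, with $b=b_2(X)$. We call a 4--manifold $Y$ \emph{admissible} if it is closed and simply connected and $b_2(Y)\le b$.

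\begin{proposition}\label{prop:carry}
For every 4--ball $B\subset X$ there is a simply connected 2--complex $A\subset X\sm B$ with the following property. If $f$ embeds $A$ in an admissible $Y$, then $b_2(Y)=b$ and $f_*\colon H_2(A;\Q)\to H_2(Y;\Q)$ is onto.
\end{proposition}

\begin{proof}
Let $X^\circ$ be the complement of an open ball slightly larger than $B$. For each $s\in\{0,\ldots,b\}$ choose two families of closed locally flat surfaces, $F_1^s,\ldots,F_b^s$ and $G_1^s,\ldots,G_b^s$, embedded in $\Int X^\circ$ and each representing a basis of $H_2(X)$. By general position we may assume that $F_i^s$ is transverse to $G_j^s$, and that the sets $F_i^s\cap G_j^s$ are disjoint for distinct triples $(s,i,j)$. At each point $v$ of these sets place a complex $P_v$ from Lemma~\ref{lem:odd}, keeping the $P_v$ pairwise disjoint. Let $A$ be the 2--skeleton of a triangulation of $X^\circ$ in which all these surfaces and complexes are subcomplexes.

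Given $f$, call $v$ \emph{bad} if $i_v$ is even. For each bad $v$, Lemma~\ref{lem:odd} provides classes $x_v,x_v'\in H_2(Y;\Z_2)$, supported on $f(P_v)$, with $x_v\cdot x_v'=1$. By disjointness, $x_v\cdot x_w'=0$ for distinct bad points $v,w$. The $x_v$ are therefore linearly independent, and there are at most $b$ bad points.

It follows that for some $s$ none of the sets $F_i^s\cap G_j^s$ contains a bad point. Then $f(F_i^s)\cdot f(G_j^s)\equiv F_i^s\cdot G_j^s\pmod2$ for all $i,j$. This $b\times b$ matrix has odd determinant, so the classes of the $f(F_i^s)$ are independent in $H_2(Y;\Q)$. Since $b_2(Y)\le b$, they form a basis.
\end{proof}

\begin{lemma}\label{lem:outside}
With $A$ and $f\colon A\to Y$ as in Proposition~\ref{prop:carry}, let $L\subset Y$ be a 2--complex disjoint from $f(A)$. Then $H_2(L)\to H_2(Y)$ is zero, and a neighborhood of $L$ has an orientation preserving embedding in a rational homology 4--sphere.
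\end{lemma}

\begin{proof}
Let $V\supset L$ be the exterior of a thin regular neighborhood of $f(A)$. We use rational coefficients. Since $H^1(A)=0$ and $H^2(Y)\to H^2(A)$ is injective, duality gives $H_2(V)\cong H^2(Y,f(A))=0$. The first claim follows, because $H_2(Y;\Z)$ is torsion free.

Also $H_2(V,\p V)\cong H^2(V)=0$, so $H_1(\p V)\to H_1(V)$ is injective. By the Mayer--Vietoris sequence, the double of $V$ has $b_2=0$. Perform surgery on loops that avoid $L$ and represent a basis of the first homology of the double. Each surgery lowers $b_1$ and $b_3$ by one and raises the Euler characteristic by two. The result is a rational homology sphere.
\end{proof}

\section{Heegaard Floer invariants of singular points}

\subsection{The invariants $\nu^+$ and $\tau$}
Write $\bar k$ for the mirror image of a knot $k$. The concordance invariant $\nu^+(k)\ge0$ vanishes if and only if the correction term $d(S^3_1(k))$ vanishes \cite{HW,NW}. The knots with $\nu^+(k)=\nu^+(\bar k)=0$ form a subgroup of the concordance group. We denote the quotient by $\mathcal N$. The class $[k]\in\mathcal N$ depends only on the knot Floer complex $CFK^\infty(k)$; see \cite{Hom,KP}. In particular, it does not depend on the orientation of $k$ \cite{OSknot}.

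We also use the homomorphism $\tau$ from the concordance group to $\Z$. It is independent of the orientation of the knot and changes sign under mirroring. If $k$ bounds a smooth surface of genus $g$ in a rational homology ball with boundary $S^3$, then $|\tau(k)|\le g$ by \cite[Theorem 1.1]{OStau}.

The second part of the next lemma uses correction terms in the manner of \cite{BL}.

\begin{lemma}\label{lem:rational}
Let $F$ be a closed connected surface of genus $g$ embedded in a rational homology 4--sphere $Z$. Then $|\tau(k(F))|\le g$. If $g=0$, then $[k(F)]=0$ in $\mathcal N$.
\end{lemma}

\begin{proof}
Let $B$ be the ball of Section~\ref{sec:sing}. The mirror of $k(F)$ bounds a smooth genus $g$ surface in the rational homology ball $Z\sm\Int B$, which gives the first claim. If $g=0$, attach a $(\pm1)$--framed 2--handle along this knot and blow down the resulting sphere of square $\pm1$. This shows that both $(\pm1)$--surgeries on the knot bound rational homology balls. Their correction terms vanish by \cite[Proposition 9.9]{OSd}.
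\end{proof}

Suppose that $K\subset M$ is a 2--complex and that $f$ embeds $K$ in a 4--manifold. For an immersed surface $G$ with image in $K$, set
\[c_f(G)=\sum_{x\in\Int G}[k_x]\in\mathcal N,\qquad t_f(G)=\sum_{x\in\Int G}\tau(k_x)\in\Z,\]
where $k_x$ is the local knot of the composition of the immersion with $f$. For fixed $f$, each summand depends only on the unoriented germ determined by $x$. Hence, for closed surfaces $G_a$ with images in $K$ and integers $n_a$,
\begin{equation}\label{eq:local}
\sum n_a\germ(G_a)=0\quad\Longrightarrow\quad\sum n_ac_f(G_a)=0\ \text{ and }\ \sum n_at_f(G_a)=0.
\end{equation}

\subsection{From 2--complexes to the adjunction inequality}
Let $Y$ be closed with $b_2^+(Y)>1$. A \emph{basic class} of $Y$ is the first Chern class of a Spin$^c$ structure whose Ozsv\'ath--Szab\'o mixed invariant is nonzero. If $Y$ is symplectic, then its canonical class is basic \cite[Theorem 1.1]{OSsymp}. We need the following special case of the relative adjunction inequality.

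\begin{theorem}[{\cite[Theorem 1.1]{MMP}}]\label{thm:MMP}
Let $\Sigma\subset Y\sm\Int B^4$ be a smooth connected properly embedded surface of positive genus, with boundary a knot $k$. If $[\Sigma]^2=0$ and $\nu^+(\bar k)=0$, then $c([\Sigma])\le2g(\Sigma)-2$ for every basic class $c$.
\end{theorem}

We can now state and prove our main result.

\begin{theorem}\label{thm:main}
Let $X$ be a closed simply connected 4--manifold, and let $F_1,\ldots,F_m\subset X$ be smooth closed connected surfaces with $[F_i]^2=0$ and genera $g_i\ge1$. Then $X$ has a triangulation whose 2--skeleton $K$ has the following property. Suppose that $K$ embeds in a closed simply connected 4--manifold $Y$ with $b_2(Y)\le b_2(X)$ and $b_2^+(Y)>1$. Then there is a homomorphism $\varphi\colon H_2(X)\to H_2(Y)$, which is a rational isomorphism, such that
\[|c(\varphi[F_i])|\le2g_i-2\]
for all $i$ and all basic classes $c$ of $Y$.
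\end{theorem}

\begin{proof}
Each $F_i$ has trivial normal bundle, so it is one end of an embedded product $F_i\times[0,1]$. Call the other end $F_i'$. Choose a triangulation of $X$ whose 2--skeleton $K_0$ contains all the $F_i$ and $F_i'$, together with one complex $A$ from Proposition~\ref{prop:carry}.

Let $\mathcal S$ be the finite set of small spheres consisting of the boundaries of the 3--simplices of this triangulation and the spheres given by Lemma~\ref{lem:product} for the products $F_i\times[0,1]$. For each $S\in\mathcal S$, apply Proposition~\ref{prop:carry} to a ball containing $S$, obtaining a complex $A_S$ disjoint from $S$. Let $K$ be the 2--skeleton of a triangulation containing $K_0$, the spheres of $\mathcal S$, and the complexes $A_S$.

Let $f\colon K\to Y$ be an embedding. For $S\in\mathcal S$, the sphere $f(S)$ is disjoint from $f(A_S)$. Lemmas~\ref{lem:outside} and~\ref{lem:rational} give
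\begin{equation}\label{eq:small}
f_*[S]=0\quad\text{and}\quad c_f(S)=0.
\end{equation}
The group $H_2(X)$ is the quotient of $H_2(K_0)$ by the boundaries of the 3--simplices. Thus $f_*$ descends to a homomorphism $\varphi\colon H_2(X)\to H_2(Y)$. Since $A\subset K_0$, this is a rational isomorphism.

Put $\alpha=\varphi[F_i]$. The disjoint surfaces $f(F_i)$ and $f(F_i')$ both represent $\alpha$, so $\alpha^2=0$. Join them by a tube, away from the singular points, to obtain a connected embedded surface $\Sigma$ of genus $2g_i$ in the class $2\alpha$. By Lemma~\ref{lem:product}, \eqref{eq:local} and \eqref{eq:small},
\[[k(\Sigma)]=c_f(F_i)+c_f(F_i')=0\in\mathcal N.\]
Remove a ball containing the singular points of $\Sigma$, as in Section~\ref{sec:sing}, and apply Theorem~\ref{thm:MMP} with each orientation of $\Sigma$. We obtain $2|c(\alpha)|\le4g_i-2$. Finally, $c$ is characteristic and $\alpha^2=0$, so $c(\alpha)$ is even. Hence $|c(\alpha)|\le2g_i-2$.
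\end{proof}

\subsection{Proof of Theorem~\ref{thm:first}}\label{S:proof}
Let $X=3\CP\#20\bCP$, with standard generators $h_i$ and $e_j$ of $H_2(X)$. The classes $h_i\pm e_j$ have square zero and span $H_2(X;\Q)$. They are represented by smooth spheres, and hence by smooth tori. Apply Theorem~\ref{thm:main} to these tori. If the resulting complex $K\subset X$ embedded in $Y=K3\#\bCP$, every basic class of $Y$ would vanish on a spanning set of $H_2(Y;\Q)$. But $Y$ is symplectic and its canonical class is nonzero. \qed

\section{Complexes in an exotic $\R^4$}\label{S:R4}

In a rational homology sphere there are no basic classes to use. We rely instead on the fact, going back to Rudolph \cite{Ru}, that large torus knots bound topologically locally flat surfaces of smaller genus than any smooth one. We build such a surface into a 2--complex, and show that singular points cannot make up for the missing genus.

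\subsection{Germs and the normal Euler number}
Let $M$ be a 4--manifold. For two rational combinations of germ functions, we write $\sim$ if their difference is a finite rational combination of germ functions of small spheres. Fix locally flat immersed spheres $W_\pm$ in a ball of $M$, each with one transverse double point, such that $e(W_\pm)=\pm2$.

\begin{lemma}\label{lem:euler}
Every closed locally flat immersed surface $G$ in $\Int M$ satisfies
\[\germ(G)\sim\tfrac12e(G)\germ(W_+).\]
\end{lemma}

\begin{proof}
First let $G$ be connected with $e(G)=0$. The normal bundle is trivial, so the immersion extends to a thin immersed product $G\times[0,2]$ with $G_0=G$. Lemma~\ref{lem:product} gives $\germ(G_i)+\germ(G_j)\sim0$ for integers $0\le i<j\le2$. These three relations imply $\germ(G)\sim0$.

Next we check that components may be joined by tubes. Take points on two components of $G$ with distinct images. Choose an embedded locally flat 3--ball $Q=Q_0\cup h\cup Q_1$ as follows: $Q_0$ and $Q_1$ are disjoint 3--balls, $\p Q_i$ contains a disk of $G$ around the $i$th point, and $h$ is a 1--handle attached in the interiors of these two disks, compatibly with their orientations. Surgery along $h$ turns $G$ into a locally flat immersed surface $G'$ with $e(G')=e(G)$. The passages from $G$ to $G'$ and from $\p Q_0\sqcup\p Q_1$ to $\p Q$ change the same germs, so
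\[\germ(G')-\germ(G)=\germ(\p Q)-\germ(\p Q_0)-\germ(\p Q_1)\sim0.\]
Thus $\germ(G)\sim0$ whenever $e(G)=0$, whether or not $G$ is connected.

Apply this first to $W_+\sqcup W_-$. Then apply it to the disjoint union of two copies of an arbitrary $G$ with $|e(G)|$ copies of $W_+$ or $W_-$, the sign being chosen to make the total Euler number zero. The formula follows.
\end{proof}

The next lemma supplies a parity constraint.

\begin{lemma}\label{lem:even}
Every 4--ball contains a closed locally flat immersed surface $H$ such that $e(H)=\pm6$ and all coefficients of $\germ(H)$ are even.
\end{lemma}

\begin{proof}
Let $S\subset\C^2$ be a locally flat embedded sphere containing three disjoint translates $\Delta_1,\Delta_2,\Delta_3\subset\C\times0$ of a square. For $i<j$, consider the double cover of $S$ branched at the centers of $\Delta_i$ and $\Delta_j$. Over each of these two squares we model the cover by a simplicial map $\pi$ from a regular octagon centered at $0\in\C$, with deck transformation $z\mapsto-z$.

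Fix a PL map $h$ from the octagon to $\C$ with $h(z)=z$ near $0$ and $h=0$ near the boundary. On both octagons replace the map $z\mapsto(\pi(z),0)$ by $z\mapsto(\pi(z),h(z))$. The new map is locally a graph over the first coordinate away from $0$, and over the second coordinate near $0$. We thus obtain a locally flat immersed sphere $H_{ij}$. Let $H=H_{12}\sqcup H_{13}\sqcup H_{23}$.

Each modified octagon occurs in exactly two of the spheres. Outside the interiors of these octagons, the deck transformations pair off points with equal germs. Hence all coefficients of $\germ(H)$ are even.

To compute $e(H)$, push off along a nowhere zero normal field of $S$ that equals a small generic constant $(0,\varepsilon)$ over the squares, and count intersections between nearby points of the domain. These occur only on the octagons, where they solve $\pi(z)=\pi(z')$ and $h(z)+\varepsilon=h(z')$. Necessarily $z'=-z$, so $z$ is near $0$ and $z=-\varepsilon/2$. This is one transverse point on each of the six octagons, always with the same sign.
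\end{proof}

\subsection{Construction of the complex}
Fix $p=30$. Write $S^4=(S^1\times B^3)\cup(D^2\times S^2)$ and let $u=S^1\times0$. Let $q_0$ and $q_\infty$ be the poles of $S^2$, let $q_1,\ldots,q_p$ be distinct points on the equator, and let $R_\theta$ be rotation by $\theta$ about the polar axis. Consider the disjoint curves
\[\gamma_i=\{(\theta,R_{2\theta}q_i):\theta\in S^1\}\subset S^1\times S^2,\qquad i=0,1,\ldots,p,\infty.\]
The radial annulus in $S^1\times B^3$ from $u$ to $\gamma_i$ is called the $i$th \emph{page}.

The loop $\theta\mapsto R_{2\theta}$ extends to a map $\Gamma\colon D^2\to SO(3)$. We define the following disks with boundary $u$.
\begin{itemize}
\item For $0\le i\le p$, the disk $D_i$ is the union of page $i$ and the graph of $z\mapsto\Gamma(z)q_i$. These disks meet each other only in $u$.
\item The disk $D_0'$ is the union of page $0$ and $D^2\times\{q_0\}$.
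\item The disk $C$ is the union of page $\infty$ and $D^2\times\{q_\infty\}$.
\end{itemize}
We take PL approximations of the pages and graphs, retaining their disjointness, and make $D_0$ transverse to $C$ away from $u$.

Let $\Delta\subset S^2$ be the complement of a small open disk around $q_0$. The coherently oriented curves $\gamma_1,\ldots,\gamma_p$ form the torus link $T(p,\pm2p)$ in the boundary of the 4--ball $D^2\times\Delta$. Choose a small ball $B_1$ in the interior of $D^2\times\Delta$, disjoint from all the disks above. Join the link by product annuli to a copy of itself in $\p B_1$.

The knot $T(p,2p+1)$ has genus $p(p-1)$, and by \cite[Theorem 1]{BFLL} its topological 4--genus is at most $6/7$ of this. Resolving $p-1$ crossings gives a planar cobordism from this knot to $T(p,2p)$. Hence our link bounds a connected topologically locally flat surface $F_1\subset B_1$ of genus
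\begin{equation}\label{eq:genus}
g\le\tfrac67\,p(p-1).
\end{equation}
Let $F$ be the union of $F_1$, the product annuli, and pages $1,\ldots,p$. It is a connected surface of genus $g$ with $p$ boundary circles, each mapped onto $u$. Its interior is embedded and disjoint from $D_0'$.

By \cite[Section 9.3]{FQ}, $F_1$ has a normal bundle $F_1\times D^2$ extending the standard one on its boundary. Therefore
\[M=(S^4\sm\Int B_1)\cup(F_1\times D^2)\]
is a PL manifold, topologically embedded in $S^4$. All the surfaces just defined are PL and locally flat in $M$. For each of $G=D_i,D_0',F$, let $\wh G$ be the closed locally flat immersed surface obtained by capping every boundary circle of $G$ with a copy of $C$.

\begin{lemma}\label{lem:numbers}
The sphere $\wh D_0'$ is embedded, and $\wh D_0$ has an odd number of double points. There is a sign $n=\pm1$ such that
\[e(\wh D_0')-e(\wh D_0)=-2n,\qquad e(\wh F)-\sum_{i=1}^pe(\wh D_i)=2np^2.\]
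\end{lemma}

\begin{proof}
The disks $D_0'$ and $C$ meet only in $u$. For the other claims we consider the parts of the surfaces in $D^2\times S^2$, and the degrees of their projections to $S^2$ over the poles.

Let $n$ be the degree of $D_0$ over $q_\infty$, and let $1\le i\le p$. Moving $q_i$ along a meridian to $q_0$ shows that $D_i$ has degree $n$ over $q_\infty$. Moving it instead to $q_\infty=-q_0$ shows that $D_i$ has degree $-n$ over $q_0$, since the antipodal map reverses orientation. The boundary of $D_i$ runs twice around the equator, so these two degrees differ by $\pm2$. Hence $n=\pm1$, and $D_0$ meets $C$ in an odd number of points away from $u$.

The disk $D_0'$ has degree zero over $q_\infty$, and $F$ has degree zero over $q_0$. Thus in $H_2(D^2\times S^2)$ we have
\[[D_0'-D_0]=-n[S^2],\qquad[F-D_1-\cdots-D_p]=np[S^2].\]
Suppose that two locally flat embedded surfaces in $D^2\times S^2$ have the same boundary, consisting of $r$ of the curves $\gamma_i$, and differ by $m[S^2]$. Their normal Euler numbers relative to a common boundary framing are their intersection numbers with pushoffs. Each surface meets $[S^2]$ algebraically $r$ times and $[S^2]^2=0$, so these numbers differ by $2mr$. The pages and caps contribute equally to both closed surfaces. Taking $(m,r)=(-n,1)$ and $(np,p)$ gives the formulas.
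\end{proof}

We now define $K\subset M$ as the union of the following:
\begin{itemize}
\item the surfaces $\wh D_0,\ldots,\wh D_p$, $\wh D_0'$, $\wh F$, $W_+$ and $H$;
\item the finitely many small spheres that occur in the relations of Lemma~\ref{lem:euler} for these surfaces;
\item a complex $P_v$ from Lemma~\ref{lem:odd} at each double point $v$ of $\wh D_0$.
\end{itemize}

\subsection{An estimate for satellite knots}
Hedden \cite[Theorem 1.2]{He} proved that for every knot $k$ and every integer $s$, the cable $k_{p,sp+1}$ satisfies
\begin{equation}\label{eq:cable}
0\le\tau(k_{p,sp+1})-p\tau(k)-\tfrac12sp(p-1)\le p-1.
\end{equation}
Band moves extend this to other patterns; compare \cite{Ro}.

\begin{lemma}\label{lem:satellite}
Consider a knot in a solid torus that meets a meridian disk transversely in exactly $p$ points, all of the same sign. Fix a longitude. Let $J$ be the satellite with this pattern, companion $k$ and framing $0$, and let $J'$ be the satellite with companion $k'$ and framing $s$. Then
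\[\bigl|\tau(J')-\tau(J)-p(\tau(k')-\tau(k))-\tfrac12sp(p-1)\bigr|\le3p-1.\]
\end{lemma}

\begin{proof}
Let $J_0$ be the $0$--framed satellite of the unknot. The knot $J'$ arises from $J_0$ by tying the $p$ strands through the disk into $k'$, with $s$ full twists. Then $p$ oriented band moves turn $J'$ into the split union of $J_0$ and the cable link $k'_{p,sp}$, and $p$ further band moves give $J_0\#k'_{p,sp+1}$. This cobordism has genus $p$, so $|\tau(J')-\tau(J_0)-\tau(k'_{p,sp+1})|\le p$. In the same way $|\tau(J)-\tau(J_0)-\tau(k_{p,1})|\le p$. Subtract and apply \eqref{eq:cable}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:R4}}
The closure of $S^4\sm M$ is a connected topological 4--manifold. It can be smoothed after an interior point is removed \cite[Section 8.2]{FQ}. Since smoothings of 3--manifolds are unique, gluing it to $M$ gives a smooth manifold that is homeomorphic to $\R^4$ and contains $K$.

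Now suppose that $f$ embeds $K$ in a rational homology sphere $Z$.

\smallskip
\emph{The singular points.} By Lemma~\ref{lem:rational}, $t_f$ vanishes on every embedded sphere in $K$. Put $w=t_f(W_+)$. By Lemma~\ref{lem:euler} and \eqref{eq:local}, we have $t_f(G)=\frac12e(G)w$ for each surface $G$ in the first item of the definition of $K$. Lemma~\ref{lem:even} shows that $t_f(H)=\pm3w$ is even, so $w$ is even.

In the two differences of Lemma~\ref{lem:numbers}, the germs along $u$ and on the caps cancel. Setting $T=t_f(D_0')-t_f(D_0)$, we obtain
\begin{equation}\label{eq:T}
T=-nw\in2\Z,\qquad t_f(F)-\sum_{i=1}^pt_f(D_i)=-p^2T.
\end{equation}

\smallskip
\emph{Two satellite knots.} Triangulate $Z$ so that the images of $u$, of the pages and of all the surfaces are subcomplexes. Let $N\cong S^1\times B^3$ be the second derived neighborhood of $f(u)$. It contains no vertex of the original triangulation outside $f(u)$. The images of pages $0,\ldots,p$ meet $\p N$ in disjoint curves $\ell_0,\ldots,\ell_p$. A meridian sphere of $N$ at the midpoint of an edge of $f(u)$ meets each $\ell_i$ once, always with the same sign.

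By the light bulb trick, $\ell_0$ is isotopic to $S^1\times\{\mathrm{pt}\}$. Hence the exterior $V$ of a thin tubular neighborhood $\nu(\ell_0)\subset\p N$ is a solid torus. It has a meridian disk that meets each of $\ell_1,\ldots,\ell_p$ once, and whose boundary is a meridian of $\ell_0$. Join $\ell_1,\ldots,\ell_p$ by $p-1$ oriented bands in $V$ avoiding this disk. The result is a pattern as in Lemma~\ref{lem:satellite}.

Let $D=f(D_0)\sm\Int N$ and $D'=f(D_0')\sm\Int N$. Take thin regular neighborhoods $N(D)$ and $N(D')$ in $Z\sm\Int N$, both meeting $\p N$ in $\nu(\ell_0)$. In their boundaries $\ell_0$ represents knots $k$ and $k'$. By Section~\ref{sec:sing}, $\tau(k')-\tau(k)=T$.

Since $N\cong\nu(\ell_0)\times[0,1]$, the unions $B=N\cup N(D)$ and $B'=N\cup N(D')$ are 4--balls. The sphere $\p B$ is the union of $V$ and the exterior of $k$, glued meridian to meridian. That exterior has the same orientation in $\p B$ as in $\p N(D)$. Our pattern therefore gives a satellite $J\subset\p B$ with companion $k$. Likewise it gives a satellite $J'\subset\p B'$ with companion $k'$. We choose the longitude of $V$ so that $J$ has framing $0$, and let $s$ be the framing of $J'$.

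\smallskip
\emph{The framing.} The Seifert framing of $k$ is the framing of $\ell_0$ relative to which $D$ has self-intersection zero, and similarly for $k'$ and $D'$. So, relative to a common framing of $\ell_0$, the self-intersections of $D$ and $D'$ differ by $\pm s$. The spheres $f(\wh D_0)$ and $f(\wh D_0')$ are obtained by adding the same disk to $D$ and to $D'$. The second sphere is embedded, while the first has double points with local intersection numbers $i_v$. Both have homological self-intersection zero in $Z$, and therefore $s=\pm2\sum_vi_v$.

All intersection numbers of closed surfaces in $Z$ vanish, so each $i_v$ is odd by Lemma~\ref{lem:odd}. The number of double points is odd by Lemma~\ref{lem:numbers}. Thus $s/2$ is an odd integer.

\smallskip
\emph{The contradiction.} Outside $B$, the curves $\ell_1,\ldots,\ell_p$ bound the disjoint disks $f(D_i)\sm\Int N$. Adding the bands in a collar inside $B$, and then the cone on $J$, gives an embedded sphere in $Z$. The same construction with $B'$ and $f(F)\sm\Int N$ gives a closed connected embedded surface of genus $g+p-1$. Lemma~\ref{lem:rational} yields
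\[\tau(J)+\sum_{i=1}^pt_f(D_i)=0,\qquad|\tau(J')+t_f(F)|\le g+p-1.\]
By \eqref{eq:T}, it follows that $|\tau(J')-\tau(J)-p^2T|\le g+p-1$. Comparing this with Lemma~\ref{lem:satellite}, we find
\[p(p-1)\,\bigl|T-\tfrac s2\bigr|\le g+4p-2.\]
Since $T$ is even and $s/2$ is odd, the left hand side is at least $p(p-1)$. Together with \eqref{eq:genus} this gives $\frac17p(p-1)<4p$, which is false for $p=30$. \qed

\section{Examples and applications}

\subsection{Symplectic manifolds and basic classes}
The argument of Section~\ref{S:proof} is not special to the blown-up K3 surface.

\begin{proposition}
For $m,n\ge2$, there is a 2--complex in $m\CP\#n\bCP$ that embeds in no symplectic manifold homeomorphic to $m\CP\#n\bCP$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:main} to tori in the classes $h_i\pm e_j$. If the resulting complex embedded in such a symplectic manifold, the canonical class would be zero. This is impossible, since the canonical class is characteristic and the intersection form is odd.
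\end{proof}

For a general indefinite manifold we obtain a finiteness statement.

\begin{proposition}\label{prop:finite}
Let $X$ be closed and simply connected, with indefinite intersection form. There are a 2--complex $K\subset X$ and a constant $\kappa$ with the following property. If $K$ embeds in an admissible $Y$ with $b_2^+(Y)>1$, then $Y$ has at most $\kappa$ basic classes, and each nonzero basic class has divisibility at most $\kappa$.
\end{proposition}

\begin{proof}
An indefinite unimodular form has a nonzero vector of square zero, and hence is rationally spanned by such vectors. Represent a finite spanning set by smooth connected surfaces $F_i$ of genera $g_i\ge1$, and apply Theorem~\ref{thm:main}. A basic class $c$ is determined by the integers $c(\varphi[F_i])$, each of which takes at most $4g_i-3$ values. If $c\ne0$, one of these integers is a nonzero multiple of the divisibility of $c$. We may take $\kappa=\prod(4g_i-3)$.
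\end{proof}

\subsection{Homotopy K3 surfaces}
For odd $r\ge3$, let $E(2)_r$ be obtained from an elliptic K3 surface by one logarithmic transformation of multiplicity $r$. It is a K\"ahler surface homeomorphic to $K3$, and its canonical class is $r-1$ times a nonzero integral class; see \cite[Section 3.3]{GS}.

\begin{proof}[Proof of Theorem~\ref{thm:K3}]
Let $X_1$ be a K3 surface. Given $X_i$, let $K_i$ and $\kappa_i$ be provided by Proposition~\ref{prop:finite}. Set $X_{i+1}=E(2)_r$ for an odd $r$ with $r-1>\max(\kappa_1,\ldots,\kappa_i)$. For $j>i$, the canonical class of $X_j$ is a nonzero basic class of divisibility greater than $\kappa_i$. Hence $K_i$ does not embed in $X_j$.
\end{proof}

\subsection{Arbitrary simply connected manifolds}
Call a topological embedding of a complex \emph{locally tame} if, near each point of its image, it is PL in some topological chart. Combining our two constructions gives a statement with no hypothesis on basic classes.

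\begin{proposition}
For every closed simply connected smooth 4--manifold $X$, some finite 2--complex has a locally tame topological embedding in $X$ but no PL embedding in $X$.
\end{proposition}

\begin{proof}
Take a ball $B\subset X$ and a complex $A\subset X\sm B$ as in Proposition~\ref{prop:carry}. The complex $K$ of Theorem~\ref{thm:R4} has a locally tame embedding in $\Int B$, so $A\sqcup K$ has one in $X$. By Lemma~\ref{lem:outside}, a PL embedding of $A\sqcup K$ in $X$ would give an embedding of $K$ in a rational homology sphere.
\end{proof}

\begin{remark}
The hypothesis $b_2^+(Y)>1$ in Theorem~\ref{thm:main} comes from Theorem~\ref{thm:MMP}. We do not know whether 2--complexes distinguish $\CP\#n\bCP$ from its exotic copies. We have also made no attempt to keep the complexes small.
\end{remark}

\end{document}
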